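\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\mathbf d}

\begin{document}
\title{Pseudo-conformal blow up in the plane is a threshold, at any mass}
\author{Claude}
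\date{Autonomous unpublished manuscript}
\begin{abstract}
For the focusing cubic Schr\"odinger equation on $\R^2$, we prove that every $H^2$ solution which concentrates one ground state at the pseudo-conformal rate lies on a Lipschitz hypersurface of such solutions. The mass is arbitrary. On one side of the hypersurface the bubble bounces. On the other it blows up more slowly, and obeys the log-log law if the mass is close to that of the ground state. We then classify all solutions with smooth localized data near the ground state.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the mass-critical focusing nonlinear Schr\"odinger equation in the plane,
\begin{equation}\label{nls}
iu_t+\Delta u+|u|^2u=0,\qquad u(0)=u_0\in H^1(\R^2).
\end{equation}
The flow preserves
\begin{itemize}
\item the mass $M(u)=\int|u|^2$,
\item the energy $E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4$,
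\item the momentum $P(u)=\Im\int\bar u\nabla u$.
\end{itemize}
Translations, phase rotations, Galilean boosts and the scaling $u\mapsto\la^{-1}u(t/\la^2,x/\la)$ map solutions to solutions. So does the pseudo-conformal transformation
\begin{equation}\label{pc}
u\mapsto\frac{1}{1+ct}\,e^{\frac{ic|x|^2}{4(1+ct)}}\,u\Big(\frac t{1+ct},\frac x{1+ct}\Big),\qquad c\in\R .
\end{equation}

\subsection{Setting of the problem and statement of the main results}
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. There are two classical ways in which a solution concentrates $Q$ in finite time. The first is that of the explicit solution
\[
S(t,x)=|t|^{-1}Q(x/t)\,e^{i|x|^2/(4t)-i/t},\qquad \|\nabla S(t)\|_{L^2}\sim|t|^{-1}.
\]
The second is the log-log law of Perelman \cite{Per} and Merle and Rapha\"el \cite{MR1,MR3},
\begin{equation}\label{loglog}
\|\nabla u(t)\|_{L^2}^2=\big(\|\nabla Q\|_{L^2}^2+o(1)\big)\frac{\log|\log(T-t)|}{2\pi(T-t)} .
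\end{equation}
Merle \cite{M90} used the first, and Fan \cite{Fan} the second, to build solutions with $m$ prescribed blow up points. We ask how the two regimes fit together in the space of initial data.

The log-log regime is open \cite{R}. The pseudo-conformal regime is expected to have codimension one. This is Perelman's conjecture, stated in \cite{KS} on the line and recalled in \cite{MRS} for the plane. It is the first of the three open problems on this equation in the survey \cite{MMRS}. The third is to classify the flow near $Q$.

Bourgain and Wang \cite{BW} constructed solutions which behave like $S(t)+u^*$, with $u^*$ smooth and vanishing to high order at the origin. On the line, Krieger and Schlag \cite{KS} obtained a set of codimension one by Schauder's theorem, without uniqueness or continuous dependence. In the plane, Merle, Rapha\"el and Szeftel \cite{MRS} found one curve through each small radial Bourgain--Wang solution which passes from scattering to log-log blow up. Manifolds of this kind are known for the critical KdV equation \cite{MMNR} and the self-dual Chern--Simons--Schr\"odinger equation \cite{KK}. For recent lower bounds on the blow up rate at large mass, see \cite{KwK}.

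\begin{defn}\label{def}
A solution $u\in C([0,T),H^2)$, $T<\infty$, is \emph{pseudo-conformal} if there are continuous parameters $\la(t)\sim T-t$, $q(t)$, $\gamma(t)$ such that
\[
u(t)-\la^{-1}e^{i\gamma}Q\big((\cdot-q)/\la\big)\quad\text{stays bounded in }H^1 .
\]
\end{defn}

Throughout, $\alpha>0$ is a small universal constant. We shall see that if $M(u)<M(Q)+\alpha$, the definition reduces to the rate condition $\|\nabla u(t)\|_{L^2}\sim(T-t)^{-1}$.

\begin{thm}\label{main}
Let $U$ be a pseudo-conformal solution of any mass, with blow up time $T$. There are $\tau>0$, a neighborhood $\cU$ of $U(0)$ in $H^2$, and a Lipschitz hypersurface $\cM\ni U(0)$ dividing $\cU$ into two open sets $\cU_\pm$, with the following properties.
\begin{itemize}
\item[$(0)$] If $u_0\in\cM$, then $u$ is pseudo-conformal and blows up before $T+\tau$.
\item[$(-)$] If $u_0\in\cU_-$, then $u$ exists on $[0,T+\tau]$.
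\item[$(+)$] If $u_0\in\cU_+$, then $u$ blows up at a time $T^+<T+\tau$, and $\|\nabla u(t)\|_{L^2}\le C(u_0)(T^+-t)^{-4/7}$. If $M(u_0)<M(Q)+\alpha$, then $u$ obeys the log-log law.
\end{itemize}
\end{thm}

Here $\cM$ is the graph of a Lipschitz function over a ball in a closed hyperplane of $H^2$, in the direction of a Schwartz function. The sets $\cU_\pm$ lie above and below this graph.

\begin{cor}\label{cor}
The data $u_0\in H^2$ with $M(u_0)<M(Q)+\alpha$ which blow up at the rate $(T-t)^{-1}$ are contained in countably many Lipschitz hypersurfaces. Each of them is a limit of log-log data.
\end{cor}

Near the minimal mass solution the description is global in time. We say that $u$ \emph{scatters} if it is global forward in time and $u\in L^4_{t,x}$ there.

\begin{thm}\label{thmS}
For $U(t)=S(t-1)$ and $\cU$ small enough, all solutions with data in $\cU_-$ scatter. Thus $\cM$ separates scattering from log-log blow up.
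\end{thm}

\begin{thm}\label{thmQ}
Let $\mathcal Z=\{u\in H^2:|x|^2u\in L^2\}$. If $u_0$ is close to $Q$ in $\mathcal Z$, then exactly one of the following holds.
\begin{enumerate}
\item $u$ scatters.
\item $u$ blows up in finite time according to the log-log law.
\item $u$ is pseudo-conformal.
\item $u$ is global, and for some $u_+\in L^2$, as $t\to\infty$,
\begin{equation}\label{resol}
u(t)=\frac{e^{i\gamma(t)+i\xi(t)\cdot x}}{\la(t)}Q\Big(\frac{x-q(t)}{\la(t)}\Big)+e^{it\Delta}u_++o_{L^2}(1),
\end{equation}
where $\la(t)$ has a finite positive limit.
\item $u$ is global, and \eqref{resol} holds with $\la(t)^2=(2\pi+o(1))\,t/\log\log t$.
\end{enumerate}
There is a Lipschitz hypersurface through $Q$ which contains the data of types \emph{(3)} and \emph{(4)}. Types \emph{(2)} and \emph{(5)} lie strictly on one side of it. All five types occur, and the union of \emph{(1)} and \emph{(2)} is open and dense.
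\end{thm}

\begin{rem}
Theorem \ref{main} requires no symmetry or decay of the data, and no smallness or flatness of the radiation. It applies to all Bourgain--Wang solutions. The proof also shows that, for any pseudo-conformal solution, $(T-t)\|\nabla U(t)\|_{L^2}$ converges and the radiation converges strongly in $H^1$.
\end{rem}

\begin{rem}
We do not treat several bubbles, faster rates, or data which are only in $H^1$. At large mass we prove the rate bound in $(+)$, but not the exact law \eqref{loglog}.
\end{rem}

\subsection{Notation}
We write $(g,h)=\Re\int g\bar h$, $\|g\|=\|g\|_{L^2}$, $g=g_1+ig_2$, $f(g)=|g|^2g$, $\Lambda=1+y\cdot\nabla$, and
\[
\|g\|_{\loc}=\|\jy^{-2}g\|,\qquad\|g\|_*=\|\nabla g\|+\|g\|_{\loc}.
\]
By Hardy's inequality, an exponential weight gives a norm equivalent to $\|\cdot\|_*$. Test functions are dense for this norm, and its bounded sets are precompact for $\|\cdot\|_\loc$.

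Operators are real-linear. An operator $K$ is \emph{local of order $k$} if $\jy^NK\jy^N$ maps $H^m$ to $H^{m-k}$ for all integers $N,m$. A \emph{local form of degree $k$} is a function $C(g)=C(g,\dots,g)$, with $C$ symmetric and multilinear, such that
\[
|C(g^1,\dots,g^k)|\lesssim_N\|\jy^{-N}g^1\|\prod_{j\ge2}\|\jy^{-N}g^j\|_{H^1}\quad\text{for all }N.
\]
Finally, $\chi$ is a smooth radial nonincreasing cut-off, equal to $1$ on $B_1$ and supported in $B_2$.

\subsection{A review of the results we use, and heuristics}\label{review}
We use the standard Cauchy theory \cite{Caz}, including the fact that scattering is an open condition in $L^2$. We also use the following published results.

\smallskip\noindent\textbf{(F1)} \cite{W83,M93} An $H^1$ solution with $M(u)\le M(Q)$ which blows up in finite time is $S$, up to the symmetries.

\smallskip\noindent\textbf{(F2)} \cite{MR1,R} If $M(u)\le M(Q)+\alpha$, $u\neq0$ and $E(u)\le\alpha\|\nabla u\|^2$, then, up to scaling, translation and phase, $u$ is within $o_{\alpha\to0}(1)$ of $Q$ in $H^1$.

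\smallskip\noindent\textbf{(F3)} \cite{MR1,MR2,MR3,R}, see also \cite{MMRS}. Let $M(u)<M(Q)+\alpha$, and let $u$ blow up at $T<\infty$. Then either \eqref{loglog} holds or $\|\nabla u(t)\|\gtrsim(T-t)^{-1}$. In both cases $u(t)-\la^{-1}e^{i\gamma}Q((\cdot-q)/\la)$ converges in $L^2$ for suitable parameters, and in the first $\la^2=(2\pi+o(1))(T-t)/\log|\log(T-t)|$. In this range of masses, the log-log data form an open subset of $H^1$ containing all data of negative energy.

\smallskip\noindent\textbf{(F4)} (Spectral Property \cite{MR1,FMR}.) Let
\[
H(g)=\|\nabla g\|^2+\int Q\,(y\cdot\nabla Q)(3g_1^2+g_2^2).
\]
If $g_1\perp Q,\Lambda Q,y_jQ$ and $g_2\perp\Lambda Q,\Lambda^2Q,\partial_jQ$, then $H(g)\gtrsim\|g\|_*^2$.

\smallskip
In the plane the proof of (F4) in \cite{FMR} is numerically assisted. It underlies the planar log-log theory, including (F3) and \cite{Fan}.

Formally, a bubble which carries the mass $M(Q)+J$ has a scale satisfying $c_0\la_{tt}=-J\la^{-3}$, with $c_0=\frac14\|yQ\|^2$ and $J$ constant; see \cite{Mal,Per,MRS}. The model solution is $\la^2=t^2-J/c_0$. It bounces if $J<0$, is pseudo-conformal if $J=0$, and collapses self-similarly if $J>0$.

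The difficulty is that $J$ is not conserved. Changing $J$ by $\sigma$ changes the phase of the bubble by $\sigma\la^{-3}$. The phase in turn affects the mass exchanged with the radiation. This growth of phase differences is the obstacle identified in \cite{KS}. In the plane the rescaled radiation at the bubble has size about $\la$, against $\la^{3/2}$ for smooth data on the line. The mass flux is quadratic in the radiation, so a direct estimate of the feedback loses a factor $\la^{-2}$. The force exerted on $\la$ is also at the limit of integrability.

\subsection{Strategy and structure of the paper}
There are four ingredients.
\begin{itemize}
\item We define $J$ with the conserved particle number of the linearized flow. The flux of $J$ is then cubic.
\item We prove a smoothing estimate whose multiplier commutes with dilations. It is therefore uniform as $\la\to0$.
\item After averaging over the phase, the force on $\la$ has a sign, up to integrable errors. This replaces the missing decay.
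\item We compare solutions at equal values of the phase. The feedback is then critical with a small constant, and $J$ is monotone along transversal lines.
\end{itemize}
The last point gives uniqueness, which a topological selection of parameters as in \cite{Fan,KS} does not provide.

Section \ref{lin} states the linear estimates, which are proved in the appendices. Section \ref{dyn} sets up the decomposition and states the three main lemmas. These are proved in Sections \ref{secref}, \ref{secboot} and \ref{seccone}. The theorems are proved in Section \ref{secmain}.

\section{Description of the linearized flow}\label{lin}
Set
\[
Vg=Q^2(3g_1+ig_2),\qquad L=-\Delta+1-V,\qquad\cA=-iL .
\]
Let $\rho$ be the real radial Schwartz function with $L\rho=|y|^2Q/4$. Then
\[
\cA\rho=-\tfrac i4|y|^2Q,\quad\cA(i|y|^2Q)=-4\Lambda Q,\quad\cA\Lambda Q=2iQ,\quad\cA(iQ)=0,\quad 2(\rho,Q)=c_0 .
\]
The generalized kernel of $\cA$ is $\cK=\operatorname{span}_\R\{iQ,\Lambda Q,i|y|^2Q,\rho,\partial_jQ,iy_jQ\}$. Let $X$ be the space of tempered distributions orthogonal to $i\cK$. By \cite{W85,Kw}, $\ker L=\operatorname{span}\{iQ,\partial_jQ\}$, the space $X$ is an $\cA$-invariant complement of $\cK$, and $(Lg,g)\sim\|g\|_{H^1}^2$ on $X$. We denote by $\Pi$ the projection on $X$ along $\cK$.

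\begin{lem}\label{lemI}
There is an operator $\cI=-i+K$, with $K$ local of order $-1$, which commutes with $\cA$ and satisfies $\cI=\cI\Pi=\Pi\cI$ and $\cI^2=-\Pi$. The form $\cN(g,h)=(i\cI g,h)$ is symmetric, and
\[
\cN(g,h)=\cN(\Pi g,\Pi h),\qquad\cN(\cA g,g)=0,\qquad\cN(g)\sim\|\Pi g\|^2 .
\]
\end{lem}

The locality of $K$ is a form of an observation of Buslaev and Perelman \cite{BP}; see also \cite{Cu}. We write $\cN(g)=\|g\|^2+n(g)$, where $n(g)=(iKg,g)$. Define
\begin{equation}\label{Y}
Y=-\cI\cA-\Pi=-\Delta+W,\qquad\text{so that}\qquad\cA\Pi=\cI(1+Y).
\end{equation}
Here $W=1-\Pi-V-K\cA$ is local of order $1$, and $Y=\Pi Y=Y\Pi$ commutes with $\cA$ and $\cI$. The energy of the radiation will be
\[
\cE(g,h)=(Lg,h)-\cN(g,h)=(\nabla g,\nabla h)-(Vg+iKg,h).
\]
For $g\in X$ we have $\cE(g,h)=(i\cI Yg,h)$. The force on the scale will be the quadratic local form $B=H-\cE$.

\begin{lem}\label{lemE}
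The following hold for $g\in X$ with $\|g\|_*<\infty$.
\begin{enumerate}
\item $H^\sharp(g):=H(g)+D(g,\cA g)\gtrsim\|g\|_*^2$, where $D$ is a fixed symmetric form of finite rank with Schwartz coefficients.
\item $\cE(g)\gtrsim\|g\|_*^2$.
\item For all $R\ge1$, $\ B(g)+B(\cI g)\ge-C\big(R^{-1/2}\|g\|_*^2+R^C\|g\|_*\|Yg\|\big)$.
\end{enumerate}
\end{lem}

For a function of $(s,y)$ on an interval starting at $s_0$, let
\[
\|g\|_\cX=\sup_s\|g\|+\Big(\int\|g\|_\loc^2\,ds\Big)^{1/2}.
\]

\begin{lem}\label{kato}
Let $\cD=\partial_s-\cA+ia_0-a_1\Lambda-a_2\cdot\nabla$. Assume that the $a_j(s)$ are real, continuous and uniformly small, and that $\int|a_2|^2ds\le1$. If $g\in C_sL^2$ and $\cD g=F_1+F_2$, then
\[
\|g\|_\cX\lesssim\|g(s_0)\|+\|\jy^2F_1\|_{L^2_sL^2}+\|F_2\|_{L^1_sL^2}+\|(1-\Pi)g\|_{L^2_sL^2\cap L^\infty_sL^2},
\]
with a universal constant.
\end{lem}

No integrability of $a_0$ or $a_1$ is required.

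\section{Description of initial data and dynamic}\label{dyn}
\subsection{Geometric decomposition}
Let $\cT g=\la^{-1}e^{i\gamma}g((x-q)/\la)$ and $\Theta=e^{i\nu\cdot y-ib|y|^2/4}$. Suppose that $\|\cT_0^{-1}u-Q\|_*$ is small for some $\cT_0$ of this form. The implicit function theorem gives unique nearby parameters $(\la,\gamma,q,b,\nu,\kappa)$, smooth in $u$, such that
\begin{equation}\label{dec}
u=\cT(\tilde Q+\eps),\qquad\tilde Q=\Theta(Q+\kappa\rho),\qquad w:=\bar\Theta\eps\in X .
\end{equation}
Indeed, the derivatives of $\cT\tilde Q$ in the parameters span $\cK$. We use the rescaled time $ds=\la^{-2}dt$, and we set
\[
\eta=\cT\eps,\quad\ell=\|\jy^{-2}\eps\|_{H^1},\quad\Sigma=|\nu|^2+\|\eps\|_*^2,\quad p=b/\la,\quad v=\nu/\la .
\]
We always work under the assumption
\begin{equation}\label{A}
|b|+|\nu|+|\kappa|+\|\eps\|_*\le\alpha_1,\qquad\|\eps\|_{L^4}^4\le\alpha_1\|\nabla\eps\|^2+E_1\la^2 ,
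\end{equation}
where $\alpha_1$ is small and universal and $E_1\ge1+|E(u)|$. Both $\jy^{-4}(w-\eps)$ and $(1-\Pi)\eps$ are $O((|b|+|\nu|)\ell)$ in $H^1$. So we may exchange $w$, $\eps$ and $\Pi\eps$ in a local form at the cost of a term of higher degree.

The excess mass and the energy of the bubble are
\begin{gather}
J=M(u)-M(Q)-\cN(w)=c_0\kappa+\kappa^2\|\rho\|^2+2\kappa(\rho,w)-n(w),\label{J}\\
E_c=c_0p^2-J/\la^2 .\nonumber
\end{gather}
Define $m=(\kappa_s,\beta-\kappa,m_0,m_1,m_2,m_3)$ by
\begin{equation}\label{ode}
\begin{gathered}
\la_s/\la=m_1-b,\qquad q_s/\la=2\nu+m_2,\qquad\gamma_s=1+|\nu|^2+m_2\cdot\nu-m_0,\\
\la p_s=\beta+bm_1,\qquad\la v_s=-m_3-\tfrac12bm_2 .
\end{gathered}
\end{equation}
In particular $\beta=b_s+b^2-2bm_1$. From now on $\cD$ is the operator of Lemma \ref{kato} with $(a_0,a_1,a_2)=(\gamma_s-1,\la_s/\la,q_s/\la)$. Equivalently,
\begin{equation}\label{D}
\cD=\la^2\cT^{-1}(\partial_t-i\Delta)\cT-iV .
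\end{equation}

\begin{lem}\label{alg}
The quantities $m$ and $J_s$ are smooth functions of $(\kappa,w)$ alone. They and their differentials satisfy
\begin{equation}\label{m}
\begin{aligned}
|m|&\lesssim(|\kappa|+\ell)^2,&|dm|&\lesssim(|\kappa|+\ell)\big(|d\kappa|+\|\jy^{-4}dw\|\big),\\
|J_s|&\lesssim\ell(|\kappa|+\ell)^2,&|d(J_s)|&\lesssim(|\kappa|+\ell)^2\big(|d\kappa|+\|\jy^{-4}dw\|\big).
\end{aligned}
\end{equation}
There is a cubic local form $C$, with $|C(w)|\lesssim\ell\|\eps\|_\loc^2$, such that
\begin{align}
J_s&=C(w)+O\big(\ell(|\kappa|+\ell)(|\kappa|+\ell^2)\big),\label{Js}\\
c_0\beta&=J+B(w)+O\big(|\kappa|(|\kappa|+\ell)+\ell^3\big).\label{beta}
\end{align}
With $\mu=|b|+|\nu|+|\kappa|+\ell$,
\begin{align}
2\la^2E(u)&=c_0b^2+M(Q)|\nu|^2-J+\cE(\eps)-\tfrac12\|\eps\|_{L^4}^4+O(\kappa^2+\mu^3),\label{en}\\
\la P(u)&=M(Q)\nu+P(\eps)+O(\mu^2).\label{mom}
\end{align}
Finally,
\begin{equation}\label{eq}
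\cD\eps=if(\eps)+G .
\end{equation}
Each term of $G$ is a Schwartz function, depending smoothly on $(b,\nu,\kappa)$, times one of $b\eps$, $\nu\eps$, $\kappa\eps$, $\eps^2$, $m$, $\kappa^2$. Factors $\eps$ may be conjugated.
\end{lem}

\begin{proof}
Let $h=\kappa\rho+w$ and $N(h)=Q(2|h|^2+h^2)+f(h)$. Substituting \eqref{dec} into \eqref{nls} gives
\begin{equation}\label{h}
h_s=\cA h+iN(h)+\Gamma(Q+h),\qquad\Gamma=i\big(\tfrac\beta4|y|^2+m_3\cdot y+m_0\big)+m_1\Lambda+m_2\cdot\nabla .
\end{equation}
Projecting on $\cK$ and on $X$, we get
\begin{equation}\label{w}
\kappa_s\rho-\Gamma Q-\kappa\cA\rho=(1-\Pi)(iN(h)+\Gamma h),\qquad w_s=\cA w+\Pi(iN(h)+\Gamma h).
\end{equation}
The left side of the first equation is a linear isomorphism from $m$ onto $\cK$. Solving for $m$ gives the first line of \eqref{m}.

The second equation and mass conservation give $J_s=-2\cN(w,iN(h)+\Gamma h)$. The only terms without decaying coefficients are $(w,if(w))$ and $(w,\Gamma w)$, and they vanish. This computation is valid for Schwartz $w$. It extends by density, because the right side of \eqref{J} is local. We obtain the second line of \eqref{m}, and \eqref{Js} with $C(w)=-2\cN(w,iQ(2|w|^2+w^2))$. The bound on $C$ follows from $\|g\|_{L^3}^3\lesssim\|g\|^2\|g\|_{H^1}$ and $H^2\subset L^\infty$.

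Pairing \eqref{h} with $i\Lambda Q$ gives $c_0(\beta-\kappa)=(N(h),\Lambda Q)+(\Gamma h,i\Lambda Q)$. The part quadratic in $w$ is $\int Q\Lambda Q(3w_1^2+w_2^2)=B(w)-n(w)$. Together with \eqref{J} this is \eqref{beta}.

For \eqref{en}, put $k=\tilde Q-Q+\eps$ in the identity
\[
2E(Q+k)+M(Q+k)-M(Q)=(Lk,k)-2\int Qk_1|k|^2-\tfrac12\int|k|^4 .
\]
The linear part of $\tilde Q-Q$ is $k_0=\kappa\rho-\frac i4b|y|^2Q+i\nu\cdot yQ\in\cK$. It satisfies $(Lk_0,w)=0$ and $(Lk_0,k_0)=c_0b^2+M(Q)|\nu|^2+O(\kappa^2)$, which gives \eqref{en}. Similarly, \eqref{mom} follows from $(w,i\nabla Q)=0$. Lastly, \eqref{eq} holds with
\[
G=i\big(f(\tilde Q+\eps)-f(\tilde Q)-f(\eps)-V\eps\big)+\Theta\big(\Gamma(Q+\kappa\rho)+\kappa\cA\rho+iN(\kappa\rho)-\kappa_s\rho\big).\qedhere
\]
\end{proof}

Since $L^1\subset H^{-2}$, \eqref{D} and \eqref{eq} give, with a constant depending on the mass,
\begin{equation}\label{weak}
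\|\eta_t\|_{H^{-2}}\lesssim1+(\|\eps\|_*+\kappa^2)/\la .
\end{equation}

\subsection{Description of the initial data}
\begin{lem}\label{ref}
Let $U\in C([0,T),H^2)$ satisfy \eqref{A} near $T$, with $\la\sim T-t$. Then, as $t\to T$,
\begin{gather*}
p\to p_*>0,\qquad\frac\la{T-t}\to p_*,\qquad v\to v_*,\qquad q\to q_*,\qquad\eta\to u^*\ \text{in }H^1,\\
\ell=o(\la),\qquad\|Y\eps\|=o(\la^{3/2}),\qquad J=O(\la^{5/2}).
\end{gather*}
\end{lem}

A pseudo-conformal solution satisfies the hypothesis. Indeed, for the parameters of Definition \ref{def}, $\cT_0^{-1}U-Q$ is $O(\la^{1/2})$ in $L^4$ and in $\|\cdot\|_*$. The same is then true of $\eps$, and $|b|+|\nu|+|\kappa|\lesssim\la^{1/2}$. By (F2), the hypothesis also holds if $M(U)<M(Q)+\alpha$ and $\|\nabla U\|\sim(T-t)^{-1}$. The conclusion then shows that $U$ is pseudo-conformal.

Fix such a $U$. By translation and scaling we assume $T=0$, $q_*=0$, $p_*=1$; the initial time is now negative. Constants may depend on $U$. Let
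\[
\dd=|E_c-c_0|+|v-v_*|+\ell/\la+\|\eta-u^*\|_{H^1}.
\]
We choose, in this order, a small $\delta>0$, a time $t_0=-\la_0$ very close to $0$, and a very small $H^2$ ball $\cU$ around the initial value of $U$. Then all solutions with data in $\cU$ satisfy
\begin{equation}\label{init}
|p-1|+\dd+\la^{-3/2}\|Y\eps\|\le\delta^2,\qquad|J|\lesssim\la^{5/2},\qquad\la\sim\la_0\qquad\text{at }t=t_0 .
\end{equation}
Implicit constants do not depend on these three choices. We write
\[
Z(t)=\|\la^{-2}Y\eps\|_{\cX[t_0,t]} .
\]

\subsection{Description of the dynamic}
Let $p_+\ge4$ be a large constant depending on $U$. The \emph{collapse interval} $[t_0,t_1)$ of a solution is the maximal interval on which \eqref{dec} can be continued with $0<p<p_+$.

\begin{lem}\label{boot}
Let $u$ have data in $\cU$. On its collapse interval, $\la\sim T'-t$ for some $T'\ge t_1$, and
\[
\dd\lesssim\delta,\qquad Z\le\la^{-1/2},\qquad|J(t')-J(t)|\le C_*\la(t)^{5/2}\quad(t\le t').
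\]
Moreover, $u$ is of exactly one of the following types.
\begin{itemize}
\item[$(0)$] $u$ blows up at $t_1$ and is pseudo-conformal.
\item[$(+)$] $p(t_1)=p_+$, and $u$ blows up at a finite time $T^+$. For $t\ge t_1$, $\|\nabla u\|\sim\la^{-1}$ and $T^+-t\lesssim\la(t)^{7/4}\la(t_1)^{-3/4}$.
\item[$(-)$] $p(t_1)=0$, and $u$ exists on $[t_1,t_1+2\la_0]$. There $\dd\lesssim\delta$, $|p|\le2$ and $\la\sim\la(t_1)+t-t_1$.
\end{itemize}
\end{lem}

Since $\gamma_s$ is close to $1$, the phase $\gamma$ can serve as a time variable. For a family of data $u_0+\sigma\xi$, we write $\dot F$ for $\partial_\sigma F$ at fixed $t$, and $\hat F$ for $\partial_\sigma F$ at fixed $\gamma$.

\begin{lem}\label{cone}
If $\cU$ is small enough, there is a nonempty open cone $\mathcal C\subset H^2$ with the following property. Let $u_0\in\cU$ and $\xi\in\mathcal C$. If $|J|<\la^{9/4}$ on $[t_0,t]$, then
\[
\hat J(t)\gtrsim(\la(t)/\la_0)^{1/4}\hat J(t_0)>0 .
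\]
\end{lem}

\section{Proof of Lemma \ref{ref}: the pseudo-conformal regime}\label{secref}
\subsection{Local virial estimate}
We adapt the local virial estimate of \cite{MR1} and the criterion of \cite{R} to our decomposition. Let $\tilde b=b+D(w)/(2c_0)=b+O(\ell^2)$.

\begin{lem}\label{vir}
Under \eqref{A}, with universal constants,
\begin{gather}
c(b^2+\Sigma)\le J+CE_1\la^2,\qquad|J|+|\kappa|\lesssim b^2+\Sigma+E_1\la^2,\label{coer}\\
\tilde b_s\ge c\Sigma-CE_1\la^2-C\alpha_1\tilde b^2 .\label{V}
\end{gather}
Suppose that \eqref{A} holds on $[t_1,t_2)$, and that $\tilde b\ge C_0E_1^{1/2}\la$ at $t_1$, with $C_0$ large. Put $\la_1=\la(t_1)$. Then on $[t_1,t_2)$
\begin{equation}\label{crit}
\la\lesssim\la_1,\qquad t_2-t\lesssim\la^{7/4}\la_1^{-3/4},\qquad\|\eta(t)-\eta(t_1)\|_{H^{-2}}\lesssim\la_1^{1/2},
\end{equation}
where the last constant depends on the mass.
\end{lem}

\begin{proof}
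The bounds \eqref{coer} follow from \eqref{J}, \eqref{en} and Lemma \ref{lemE}(2). Insert \eqref{en} into \eqref{beta} and use $B=H-\cE$. The terms $c_0b^2$ cancel. Differentiating $D(w)$ by \eqref{w}, we find
\[
c_0\tilde b_s=M(Q)|\nu|^2+H^\sharp(\eps)+O\big(E_1\la^2+\alpha_1(b^2+\Sigma)\big).
\]
Lemma \ref{lemE}(1) gives \eqref{V}.

Let $\tilde\la=\la e^{-C_1\tilde b}\sim\la$, with $C_1$ large. As long as $\tilde b\ge\frac12C_0E_1^{1/2}\tilde\la$, \eqref{ode} and \eqref{V} give
\begin{equation}\label{tl}
(\log\tilde\la)_s\le-\tfrac12\tilde b-\Sigma,\qquad(\log\tilde b)_s\ge-\tfrac18\tilde b .
\end{equation}
So $\tilde\la$ decreases and $\tilde b\tilde\la^{-1/4}$ does not, and the condition persists. Hence $-(\tilde\la^{7/4})_t\gtrsim\tilde b\tilde\la^{-1/4}\gtrsim\la_1^{3/4}$. This gives the first two bounds in \eqref{crit}.

By \eqref{tl}, $\int\la^{1/2}(\tilde b+\Sigma)\,ds\lesssim\la_1^{1/2}$. Since $\la\lesssim\tilde b$, we have $\la^2+\la\Sigma^{1/2}+\la\kappa^2\lesssim\la^{1/2}(\tilde b+\Sigma)$. The last bound now follows from \eqref{weak}.
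\end{proof}

\subsection{Control of two derivatives}
In the next two lemmas $\la$ is small, and on an interval starting at a time $t_0$
\begin{gather}
|b|+|\nu|+\|\eps\|_*\lesssim\la,\qquad|\kappa|\lesssim\la^2,\label{R}\\
\la\sim T'-t\quad\text{for some }T'.\label{C}
\end{gather}
By \eqref{R}, $|m|\lesssim\la^2$ and the coefficients of $\cD$ are $O(\la)$. Since $\la^2ds=dt$, Lemma \ref{kato} applies on any interval of small $t$-length where \eqref{R} holds.

\begin{lem}\label{H2}
Assume \eqref{R}, \eqref{C} and $\|\eps\|_{L^\infty}\lesssim\la^{1/2}$. Then
\[
Z(t)\lesssim1+Z(t_0)+\la(t)^{-1/2}\sup_{[t_0,t]}\frac\ell\la+\int_{t_0}^t(\la^{-1}+Z)\log(\la^{-1}+Z)\,dt' .
\]
If $Z\lesssim\la^{-1/2}$, the integral is $O(\log^2\la)$.
\end{lem}

\begin{proof}
Let $g=\la^{-2}Y\eps\in X$ and $\ell_2=\|\jy^{-2}\eps\|_{H^2}$. By \eqref{Y},
\[
\ell_2\lesssim\ell+\la^2\|g\|_\loc,\qquad\|\eta\|_{H^2}\lesssim\la^{-1}+\|g\| .
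\]
The operator $Y$ commutes with $\cA$, and $\la^{-2}\Delta$ commutes with $\cD+\cA$. So $[\cD,\la^{-2}Y]$ is $O(\la^{-1})$ times local operators of order $2$. By \eqref{eq},
\[
\cD g=-i\la^{-2}\Delta f(\eps)+F_1,
\]
where
\[
\|\jy^2F_1\|\lesssim\la^{-2}\big(\la^4+\la\ell_2+\|\jy^{-2}\eps\|_{L^\infty}\ell_2\big)\lesssim\la^2+\ell/\la+\la^{1/2}\|g\|_\loc .
\]
In the last step we used $\|\jy^{-2}\eps\|_{L^\infty}\lesssim\min(\ell_2,\la^{1/2})$. The $L^1_sL^2$ norm of the other term is
\[
\int\|\Delta f(\eta)\|\,dt\lesssim\int\|\eta\|_{L^\infty}^2\|\eta\|_{H^2}\,dt .
\]
As $\eta$ is bounded in $H^1$, the inequality of \cite{BG} gives
\begin{equation}\label{bg}
\|\eta\|_{L^\infty}^2\lesssim\log(2+\|\eta\|_{H^2}).
\end{equation}
Apply Lemma \ref{kato}, absorb $\la^{1/2}\|g\|_\loc$, and use $\int_{t_0}^tds\lesssim1/\la(t)$.
\end{proof}

\subsection{Averaging over the phase}
\begin{lem}\label{avg}
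Assume \eqref{R}, \eqref{C} and $\|Y\eps\|\lesssim\la^{3/2}$. There is a universal $\theta\in(0,\frac12]$ such that, for $t\le t'$,
\begin{gather}
|J(t')-J(t)|\lesssim\la(t)^{5/2},\label{dJ}\\
c_0\big(p(t')-p(t)\big)\ge\int_t^{t'}J\la^{-3}dt''-C\la(t)^\theta,\label{dp}\\
E_c(t')\ge E_c(t)-C\la(t)^\theta\qquad\text{if }p\ge0\text{ on }[t,t'].\label{dE}
\end{gather}
\end{lem}

\begin{proof}
Under \eqref{R} alone, Lemma \ref{alg} gives
\begin{equation}\label{three}
\begin{gathered}
J_s=C(w)+O(\la^4),\qquad c_0p_s=\frac{J+B(w)}\la+O(\la^2),\\
(E_c)_s=\frac{2pB(w)}\la-\frac{C(w)}{\la^2}+O(\la^2).
\end{gathered}
\end{equation}
By \eqref{w}, \eqref{Y} and the bound on $Y\eps$, we have $w_s=\cI w+O(\la^{3/2})$ in $\jy^NL^2$ for some $N$. For a local form $F$ of degree $k$, define on $X$
\[
\bar F(g)=\frac1{2\pi}\int_0^{2\pi}F(e^{\phi\cI}g)\,d\phi,\qquad\tilde F(g)=\frac1{2\pi}\int_0^{2\pi}\phi\,F(e^{\phi\cI}g)\,d\phi .
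\]
Here $e^{\phi\cI}=\cos\phi+\cI\sin\phi$, so these are local forms. An integration by parts gives $d\tilde F(g)\cI g=F(g)-\bar F(g)$. Therefore
\begin{equation}\label{nf}
F(w)=\bar F(w)+\partial_s\tilde F(w)+O(\la^{k+1/2}).
\end{equation}
Since $C$ is odd, $\bar C=0$. Also $2\bar B(g)=B(g)+B(\cI g)$. Apply Lemma \ref{lemE}(3) to $\Pi\eps$, with $R$ a small negative power of $\la$. This gives $\bar B(w)\ge-C\la^{2+\theta}$.

Insert \eqref{nf} into \eqref{three} and integrate by parts, using $|p_s|+|\la_s/\la|\lesssim\la$. The three estimates follow, because \eqref{C} gives $\int_t^{t'}\la^{1+a}ds\lesssim\la(t)^a$ for $a>0$.
\end{proof}

\subsection{End of the proof of Lemma \ref{ref}}
\emph{Step 1: proof of \eqref{R}.} We claim that $|\tilde b|\lesssim\la$ near $T$. If $\tilde b\ge C_0E_1^{1/2}\la$ at some time, \eqref{crit} gives $T-t\lesssim\la^{7/4}$, contradicting $\la\sim T-t$. Time reversal changes the sign of $\tilde b$. So if $\tilde b\le-C_0E_1^{1/2}\la$ at $t_1$, then \eqref{A} can hold only for a time $O(\la(t_1))$ before $t_1$. This is false for $t_1$ near $T$.

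Integrating \eqref{V}, we get $\int_t^T\Sigma\,ds\lesssim\la(t)$. As $s\to\infty$, \eqref{coer} shows that $J\to0$ along a sequence. Let $a(t)=\sup_{[t,T)}\Sigma^{1/2}$. By \eqref{m} and \eqref{coer}, $|J_s|\lesssim\ell(\Sigma+\la^4)$, so $|J(t)|\lesssim a(t)\la(t)$. Then \eqref{coer} gives $a^2\lesssim\la^2+a\la$. Hence $a\lesssim\la$, and \eqref{R} follows.

\emph{Step 2: two derivatives.} Since $\int_0^t\|U\|_{L^4}^4dt\lesssim1/\la$, Strichartz estimates give the rough bound $\|U(t)\|_{H^2}\lesssim e^{C/\la}$. By \eqref{bg}, $\|\eps\|_{L^\infty}=\la\|\eta\|_{L^\infty}\lesssim\la^{1/2}$. So Lemma \ref{H2} applies from a fixed time near $T$, and $z=\la^{1/2}Z$ satisfies
\[
z(t)\le C+C\int^t(z+\la^{-1/2})\log\frac{2+z}\la\,dt' .
\]
By Osgood's lemma $z$ is bounded.

Thus $\eps/\la$ is bounded for $\|\cdot\|_*$ and locally in $H^2$, while $Y\eps/\la\to0$ and $(1-\Pi)\eps/\la\to0$. A weak limit $g$ lies in $X$ and satisfies $Yg=0$. So $\cE(g)=0$ and $g=0$. By compactness $\ell=o(\la)$. Applying Lemma \ref{H2} from later and later times gives $\|Y\eps\|=o(\la^{3/2})$.

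\emph{Step 3: the parameters.} By \eqref{dJ}, $J=O(\la^{5/2})$. By \eqref{dp}, the bounded function $p$ has a limit $p_*$. Since $\la_t=-p+O(\la)$, we get $\la/(T-t)\to p_*$, and $p_*>0$. Also $q_t$ is bounded. By \eqref{weak} and interpolation, $\eta\to u^*\in H^1$, strongly in $H^{3/4}$ and weakly in $H^1$. By \eqref{mom}, $v$ converges.

\emph{Step 4: strong convergence.} Take $T=0$ and $q_*=0$. Let $\psi_t$ be a logarithmic cut-off, equal to $0$ for $|x|\le|t|^{3/4}$ and to $1$ for $|x|\ge|t|^{2/3}$, with $|\nabla\psi_t|\lesssim(|x||\log|x||)^{-1}$. By Hardy's inequality $\psi_tu^*\to u^*$ in $H^1$. Let $\varphi=\eta(t)-\psi_tu^*$, so that $\varphi\rightharpoonup0$ in $H^1$.

On the set $|x|\ge|t|^{2/3}$, and at times $t'\ge t$, the local terms in \eqref{Y}, \eqref{D} and \eqref{eq} are negligible. So $\eta_t(t')=O(|t'|^{-1/2})$ in $L^2$ of this set. On its complement we use $H^1\subset L^8$. Together these give $\|\varphi\|\lesssim|t|^{1/2}$.

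Put $\eps'=\cT^{-1}\varphi$. Then $(1-\Pi)\eps'=O(\la^2)$, and
\[
\cE(\eps')=(i\cI Y\eps,\eps')-\la^2(\nabla(\psi_tu^*),\nabla\varphi)+O(\la^3)=o(\la^2).
\]
By Lemma \ref{lemE}(2), $\|\nabla\varphi\|\to0$. \qed

\section{Proof of Lemma \ref{boot}: collapse and bounce}\label{secboot}
In this section $o(1)$ denotes a quantity which tends to $0$ as $\la_0\to0$ and $\cU$ shrinks, with $\delta$ fixed. By the Gagliardo--Nirenberg inequality,
\begin{equation}\label{L4}
\|\eta\|_{L^4}^4\lesssim\|u^*\|_{L^4}^4+\|\eta-u^*\|^2\big(\|\nabla\eta\|^2+\|\nabla u^*\|^2\big).
\end{equation}
We fix $E_1$, depending only on $U$, so that the second condition in \eqref{A} holds whenever $\|\eta-u^*\|$ is small. We take $p_+=4C_0E_1^{1/2}$. We also fix $z\in C_c^\infty(\R^2\setminus\{0\})$ with $\|z-u^*\|_{H^1}\le\delta$.

\subsection{Estimates by the conservation laws}
Suppose that
\begin{equation}\label{bh}
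\dd\le\delta^{1/2},\qquad|p|\le p_+
\end{equation}
on an interval starting at $t_0$, and that $\la\le\delta$ there. Then \eqref{R} holds. Since $J/\la^2=c_0p^2-E_c$, \eqref{three} gives
\begin{equation}\label{eff}
\la p_t=p^2-1+O(\delta^{1/2}),\qquad\la_t=-p+O(\la).
\end{equation}
While $p\ge\frac12$, we have $-\la_t\sim1$. Once $p\le\frac12$, $p$ decreases to $-\frac12$ in a time $O(\la)$, during which $\la$ changes by a bounded factor. After that $p$ stays in $[-2,-\frac12]$. So \eqref{C} holds while $p\ge0$, and $\la\sim\la(t_1)+t-t_1$ after a zero $t_1$ of $p$. In particular $\la\lesssim\la_0$ on the intervals considered below, and they have length $O(\la_0)$.

By \eqref{weak} and \eqref{mom}, $\|\eta-u^*\|_{H^{3/4}}+|v-v_*|+|q|=o(1)$. Compare \eqref{en} for $u$ with its limit for $U$ as $t\to0$. This gives
\[
\la^{-2}\cE(\eps)=\|\nabla u^*\|^2+c_0-E_c+o(1).
\]
The support of $z$ is far from the bubble, so
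\[
\la^{-2}\cE(\eps-\cT^{-1}z)=\la^{-2}\cE(\eps)-2(\nabla\eta,\nabla z)+\|\nabla z\|^2+o(1)=c_0-E_c+O(\delta^2).
\]
Lemma \ref{lemE}(2) now gives $c(\|\eta-u^*\|_{H^1}^2+\ell^2/\la^2)\le c_0-E_c+C\delta^2$. Therefore
\begin{equation}\label{star}
E_c\ge c_0-O(\delta^2)\quad\Longrightarrow\quad\dd\lesssim\delta .
\end{equation}

\subsection{The collapse}
On the collapse interval we use the bootstrap hypotheses \eqref{bh} and $Z\le\la^{-1/2}$. They hold strictly at $t_0$, by \eqref{init}. By \eqref{bg}, Lemma \ref{H2} applies, and it gives
\[
Z\lesssim\delta^{1/2}\la^{-1/2}+\log^2\la .
\]
By \eqref{dE}, $E_c\ge c_0-2\delta^2$, so $\dd\lesssim\delta$ by \eqref{star}. Both hypotheses are improved, so they hold on $[t_0,t_1)$. The bound on the variation of $J$ is \eqref{dJ}.

If $\la\to0$ as $t\to t_1$, then $p>\frac12$ throughout by \eqref{eff}, so $\la\sim t_1-t$. This is type $(0)$. Otherwise the solution and its decomposition extend past $t_1$, and $p(t_1)\in\{0,p_+\}$.

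\subsection{The case $p(t_1)=p_+$}
We have $\tilde b\ge C_0E_1^{1/2}\la$ at $t_1$. So \eqref{crit} holds as long as \eqref{A} does. During that time $\eta-u^*$ is bounded in $L^2$ and $o(1)$ in $H^{-2}$, hence $(\eta-u^*,u^*)=o(1)$.

Also $M(u)=M(Q)+\|u^*\|^2+o(1)$ and $\|\cT^{-1}u^*\|_\loc\lesssim\la^{1/2}$. With $\eps'=\cT^{-1}(\eta-u^*)$, the definition of $J$ gives
\[
J=-\cN(\eps')+O(\alpha_1\Sigma)+o(1).
\]
By \eqref{coer} and Lemma \ref{lemI}, $b^2+\Sigma+|\kappa|+\|\eta-u^*\|^2=o(1)$. In view of \eqref{L4}, this improves \eqref{A}. So \eqref{A} and \eqref{crit} hold up to the maximal time, which is therefore finite.

\subsection{The case $p(t_1)=0$}
We continue the bootstrap \eqref{bh} on $[t_1,t_1+2\la_0]$. Now $p\le0$, so the sign of the force is of no use. We prove instead that
\begin{equation}\label{key}
\int_{t\ge t_1}\|\eps\|_\loc^2\,\frac{ds}\la\lesssim\delta^2 .
\end{equation}
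By \eqref{three} and $|C(w)|\lesssim\la\|\eps\|_\loc^2$, this gives $E_c\ge c_0-O(\delta^2)$. Then \eqref{star} closes the bootstrap.

Let $\varphi=\eta(t_1)-z$, so $\|\varphi\|_{H^1}\lesssim\delta$. Let $\varphi=\sum_{j\ge0}\varphi_j$ be its Littlewood--Paley decomposition, and set
\[
a_k=\sum_j2^{-|j-k|}\|\varphi_j\|_{H^1}+\frac1k\sum_{j\le k}\|\varphi_j\|_{H^1}.
\]
By the inequalities of Young and Hardy for sequences, $\sum a_k^2\lesssim\delta^2$. Fix $r=2^{-k}$ with $\la(t_1)\le r^2\lesssim\la_0$. By Bernstein's inequality,
\begin{equation}\label{bern}
\|\varphi-\varphi_{\le k}\|\lesssim ra_k,\qquad\|\Delta\varphi_{\le k}\|+\|\nabla\varphi_{\le k}\|_{L^\infty}\lesssim a_k/r,\qquad\|\varphi_{\le k}\|_{L^\infty}\lesssim ka_k .
\end{equation}

Let $I_k$ be the part of the bootstrap interval where $0\le t-t_1\le r^2-\la(t_1)$. On $I_k$ we have $\la\lesssim r^2$, so $l:=\log(r/\la)\gtrsim k$. With $y=(x-q(t))/\la(t)$, define
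\[
h=\chi\Big(\frac{x-q}r\Big)\Big(1-\frac{\log\jy}l\Big),\qquad\zeta=z+\varphi_{\le k}-\varphi_{\le k}(q(t_1))\,h .
\]
The last term removes the value of $\varphi_{\le k}$ at the bubble, and the factor $1/l$ compensates for the factor $k$ in \eqref{bern}.

We have $|x-q(t_1)|\lesssim\la\jy$ and $|1-h|\lesssim l^{-1}\log\jy$. So \eqref{bern} gives $|\zeta-z|\lesssim a_k\jy^{1/2}$, and
\begin{equation}\label{zeta}
\|\cT^{-1}\zeta\|_\loc\lesssim\la a_k+C_z\la^2 .
\end{equation}
The second factor in $h$ equals $l^{-1}\log\big(r/\sqrt{\la^2+|x-q|^2}\big)$. A direct computation gives
\[
\|h\|\lesssim\frac rl,\qquad\|h_t\|\lesssim1+\frac r{\la l^2},\qquad|\Delta h|\lesssim\frac1{l\la^2\jy^4}+\frac{\mathbf 1_{|x-q|\le2r}}{lr^2}.
\]
Since $\la\sim\la(t_1)+t-t_1$, we get $\int_{I_k}\|h_t\|\,dt\lesssim r/k$.

By \eqref{D} and \eqref{eq}, $g=\cT^{-1}(\eta-\zeta)$ satisfies
\[
\cD g=if(\eps)+G+iV\cT^{-1}\zeta-\la^2\cT^{-1}(\partial_t-i\Delta)\zeta .
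\]
Let $F_1$ consist of $G$, $iV\cT^{-1}\zeta$ and the contribution of the first term in the bound for $\Delta h$. Let $F_2$ be the rest. Then
\[
\|\jy^2F_1\|+\|(1-\Pi)g\|\lesssim\la a_k+C_z\la^2,\qquad\|g(t_1)\|+\|F_2\|_{L^1_s(I_k)L^2}\lesssim ra_k+C_zr^2 .
\]
Lemma \ref{kato} and \eqref{zeta} give
\[
\int_{I_k}\|\eps\|_\loc^2\,ds\lesssim r^2(a_k^2+C_z^2r^2).
\]
On $I_k\setminus I_{k+1}$ we have $\la\sim r^2$. Summing over $k$ bounds the left side of \eqref{key} by $C(\delta^2+C_z^2\la_0)$. This proves \eqref{key} and Lemma \ref{boot}. \qed

\section{Proof of Lemma \ref{cone}: monotonicity of the excess mass}\label{seccone}
While $|J|<\la^{9/4}$, Lemma \ref{boot} gives
\begin{equation}\label{tube}
p=1+O(\delta),\qquad\ell\lesssim\delta\la,\qquad|\kappa|+|m|\lesssim\delta^2\la^2,\qquad Z\le\la^{-1/2}.
\end{equation}
In particular we stay in the collapse interval, and $\|\jy^{-2}\eps\|_{H^2}\lesssim\la$. The flow is smooth on $H^2$, so all derivatives below exist. The two derivatives are related by
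\begin{equation}\label{hat}
\hat F=\dot F-\frac{\dot\gamma}{\gamma_s}F_s,\qquad(\hat F)_s=\widehat{F_s}-F_s\frac{\widehat{\gamma_s}}{\gamma_s}.
\end{equation}
In particular $\hat t=-\la^2\dot\gamma/\gamma_s$ and $\dot F=\hat F-\hat tF_t$.

We measure the variation of the radiation by $g=\cT^{-1}\dot\eta-\dot\gamma K\eps$. Then
\begin{equation}\label{doteps}
\dot\eps=g+\dot\gamma\,\cI\eps+\frac{\dot\la}\la\Lambda\eps+\frac{\dot q}\la\cdot\nabla\eps .
\end{equation}
Set
\[
\cW=\la^2(|\hat p|+|\hat v|)+\la(|\hat\la|+|\hat t|+|\hat q|)+\la^{3/2}\|g\|_{\cX[t_0,t]},\qquad\cS=\cW+|\hat J| .
\]
Divide $[t_0,t]$ into consecutive intervals $I$ on each of which $\la$ is halved; the last one may be shorter. On $I$ we have $\la\sim\la_I$, and the $s$-length of $I$ is $O(1/\la_I)$. Let $\cS_I=\sup_I\cS$.

\subsection{The radiation}
By \eqref{ode}, $\la_t$, $q_t$, $b_t$, $\nu_t$ are bounded, and $|J_t|\lesssim\la$. Hence
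\begin{equation}\label{dots}
|\dot\gamma|\lesssim\cS\la^{-3},\qquad|\dot\la|+|\dot q|+|\dot b|+|\dot\nu|+|\hat b|+|\hat\nu|\lesssim\cS\la^{-1},\qquad|\dot J|\lesssim\cS .
\end{equation}
Using \eqref{doteps}, then \eqref{J} and \eqref{m}, and then $\gamma_t=\gamma_s\la^{-2}$, we obtain
\begin{equation}\label{dots2}
\|\dot\eps\|_\loc+\|\jy^{-4}\dot w\|\lesssim\delta\cS\la^{-2},\qquad|\dot\kappa|+|\dot m|\lesssim\delta\cS\la^{-1},\qquad|(\dot\gamma)_s|\lesssim\cS\la^{-2}.
\end{equation}

Differentiate $\eta_t=i\Delta\eta+if(\eta)+\la^{-2}\cT(iV\eps+G)$ in $\sigma$. For $h=\cT^{-1}\dot\eta$ this gives
\[
\cD h=if'(\eps)h+iV(\dot\eps-h)+\dot G+\Big(i\dot\gamma-\frac{\dot\la}\la(\Lambda+2)-\frac{\dot q}\la\cdot\nabla\Big)(iV\eps+G).
\]
The terms containing both $\dot\gamma$ and $V$ add up to $\dot\gamma[i,\cA]\eps$, which is too large to be treated as an error. On the other hand,
\[
\cD(\dot\gamma K\eps)=\dot\gamma[K,\cA]\eps+\dot\gamma[\cD+\cA,K]\eps+(\dot\gamma)_sK\eps+\dot\gamma K(if(\eps)+G).
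\]
Since $K-i$ commutes with $\cA$, the two large terms cancel in $\cD g$.

The operator $[\cD+\cA,K]$ is $O(\la)$ and local of order $0$. Also $G$ is $O(\delta\la^2)$ in weighted $L^2$ and $O(\la^2)$ in weighted $H^1$. So \eqref{tube}, \eqref{dots} and \eqref{dots2} give
\[
\cD g=if'(\eps)g+F_1,\qquad\|\jy^2F_1\|\lesssim\delta\cS\la^{-1}.
\]
From $(1-\Pi)\dot w=0$, $(1-\Pi)\cI=0$ and \eqref{doteps}, we also get $\|(1-\Pi)g\|\lesssim\delta\cS\la^{-1}$.

The $L^1_sL^2$ norm of $f'(\eps)g$ is at most $C\|g\|_\cX\int\|\eta\|_{L^\infty}^2dt$. By \eqref{bg} the integral is $O(\la_0|\log\la_0|)$, so this term can be absorbed. Lemma \ref{kato} yields
\begin{equation}\label{g}
\|g\|_{\cX[t_0,t]}\lesssim\|g(t_0)\|+\delta\sum_I\cS_I\la_I^{-3/2}.
\end{equation}

\subsection{The parameters}
By \eqref{eq} and \eqref{Y}, $\eps_s=\cI\eps+\cI Y\eps+O(\la^2)$ for the norm $\|\cdot\|_\loc$. Also $\gamma_s=1+O(\la^2)$. So the term $\dot\gamma\cI\eps$ of \eqref{doteps} cancels in $\hat\eps=\dot\eps-\dot\gamma\eps_s/\gamma_s$. This is the gain from comparing solutions at equal phase. We are left with
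\[
\|\jy^{-4}\hat w\|\lesssim\|g\|_\loc+\cS\la^{-3}\|Y\eps\|_\loc+\cS\la^{-1}.
\]
By \eqref{tube}, each term is $O(\cS_I\la_I^{-3/2})$ in $L^2_s(I)$. Hence
\begin{equation}\label{what}
\int_I\|\jy^{-4}\hat w\|\,ds\lesssim\cS_I\la_I^{-2}.
\end{equation}
By \eqref{J}, $|\hat\kappa|\lesssim|\hat J|+\delta\la\|\jy^{-4}\hat w\|$. By \eqref{m} and \eqref{ode},
\[
\int_I|\hat m|\,ds\lesssim\delta\cS_I\la_I^{-1},\qquad\int_I|\widehat{\gamma_s}|\,ds\lesssim\cS_I\la_I^{-1}.
\]

Now apply \eqref{hat} to the equations for $J_s$, $p_s$, $v_s$, and to
\[
(1/\la)_s=p-m_1/\la,\qquad t_s=\la^2,\qquad q_s=2\la^2v+\la m_2 .
\]
Use \eqref{m}, \eqref{what} and $|p_s|+|v_s|\lesssim\delta\la$. We obtain
\begin{align}
\int_I|\hat J_s|\,ds&\lesssim\delta\cS_I,\label{e1}\\
\int_I(|\hat p_s|+|\hat v_s|)\,ds&\lesssim\la_I^{-2}\big(\sup_I|\hat J|+\delta\cS_I\big),\label{e2}\\
\int_I\big|\big(\widehat{1/\la}\big)_s\big|\,ds&\lesssim\la_I^{-3}\big(\sup_I\la^2|\hat p|+\delta\cS_I\big),\label{e3}\\
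\int_I(|\hat t_s|+|\hat q_s|)\,ds&\lesssim\la_I^{-1}\big(\sup_I(\la|\hat\la|+\la^2|\hat v|)+\delta\cS_I\big).\label{e4}
\end{align}

\subsection{End of the proof}
Suppose that $\cW(t_0)<\hat J(t_0)$. We make the bootstrap hypothesis $\hat J>0$ and $\cW\le C_2\hat J$ on $[t_0,t]$, with $C_2$ large. By \eqref{e1}, $\hat J$ changes by a factor $1+O(C_2\delta)$ on each $I$. For $\delta$ small it follows that
\begin{equation}\label{slow}
\hat J(t')\lesssim(\la(t')/\la(t))^{1/4}\hat J(t),\qquad t_0\le t'\le t .
\end{equation}
For $k\ge1$ we have $\sum_I\la_I^{-k}(\la_I/\la(t))^{1/4}\lesssim\la(t)^{-k}$. Also $\la^3|\widehat{1/\la}|=\la|\hat\la|$. Sum \eqref{e2}, \eqref{e3} and \eqref{e4}, in this order, and use \eqref{g}. The initial values contribute at most $C(\la/\la_0)\cW(t_0)\lesssim\hat J(t)$. We get
\[
\cW(t)\le C(1+\delta C_2)\hat J(t),
\]
with $C$ independent of $C_2$. Take $C_2=4C$. For $\delta$ small the bootstrap closes, and \eqref{slow} with $t'=t_0$ is the desired bound.

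It remains to find the cone. At $U(t_0)$, the direction $\cT(\Theta\rho)$ changes $\kappa$ and leaves $\eps$ and the other parameters fixed. In this direction $\cW(t_0)=0$ and $\hat J(t_0)=c_0+O(\la_0)>0$. The flow from the initial time to $t_0$ is a local diffeomorphism of $H^2$. Let $\xi_0$ be the preimage of this direction. By continuity, $\cW(t_0)<\hat J(t_0)$ for all data in a small ball and all $\xi$ in a ball around $\xi_0$. Let $\mathcal C$ be the cone over the latter ball. \qed

\section{Proof of the main theorems}\label{secmain}
\subsection{Proof of Theorem \ref{main}}
\emph{Step 1: the types $(\pm)$ are open.} Suppose that $\pm J>2C_*\la^{5/2}$ at some time of the collapse interval. Then $\pm J$ stays above a positive constant until $t_1$. Since $|J|\lesssim\la^2$, the type is not $(0)$. Since $c_0p^2=E_c+J/\la^2$, it is $(\pm)$. Conversely, for type $(\pm)$ we have $\pm J\sim\la^2$ just before $t_1$. So these two types are characterized by open conditions. For type $(0)$ we have $|J|\le2C_*\la^{5/2}$ throughout.

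\emph{Step 2: the types are ordered.} Consider a segment $u_0+\sigma\xi$, $0\le\sigma\le\sigma_1$, in $\cU$, with $\xi\in\mathcal C$ and $\sigma_1>0$. Assume that $u_0$ is of type $(0)$. We claim that $u_0+\sigma_1\xi$ is of type $(+)$.

Use as time variable $\omega=\la_0^{-1}+\gamma-\gamma_U(t_0)$, where $\gamma_U$ is the phase of $U$ and $\gamma$ is chosen continuously on $\cU$. While $|J|\le\la^{9/4}$ we have $\la\sim1/\omega$, by \eqref{ode} and \eqref{tube}. Let $\omega_1$ be the supremum of the levels up to which $|J|<\la^{9/4}$ for all solutions of the segment. By \eqref{init} and Lemma \ref{boot}, $\omega_1>\la_0^{-1}+1$.

For $\la_0^{-1}+1\le\omega<\omega_1$, Lemma \ref{cone} gives $\partial_\sigma J(\omega,\sigma)\ge c\,\omega^{-1/4}$, where $c>0$ is independent of $\omega$ and $\sigma$. Since $|J|\lesssim\omega^{-9/4}$, the level $\omega_1$ is finite. All the solutions reach it within their collapse intervals, and $|J|=\la^{9/4}$ there for some $\sigma'$. By monotonicity,
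\[
-C\omega_1^{-5/2}\le J(\omega_1,0)\le J(\omega_1,\sigma')\le J(\omega_1,\sigma_1).
\]
As $\omega_1$ is large, $J(\omega_1,\sigma')$ must be positive. So $J(\omega_1,\sigma_1)\gtrsim\omega_1^{-9/4}$, and the claim follows from Step 1. In the same way, $u_0-\sigma_1\xi$ is of type $(-)$ if it lies in $\cU$.

\emph{Step 3: the hypersurface.} Choose a Schwartz function $\xi\in\mathcal C$ and a closed hyperplane transversal to it. Write the data as $U_0+\psi+\sigma\xi$, where $U_0$ is the initial value of $U$ and $\psi$ lies in the hyperplane. Fix a small $\sigma_1>0$.

The solution $U$ is of type $(0)$. By Step 2, $U_0\pm\sigma_1\xi$ is of type $(\pm)$. By Step 1, so is $U_0+\psi\pm\sigma_1\xi$ for $\psi$ in a small ball. By connectedness there is $\sigma^*(\psi)\in(-\sigma_1,\sigma_1)$ which gives type $(0)$. By Step 2, the type is $(+)$ for $\sigma>\sigma^*(\psi)$ and $(-)$ for $\sigma<\sigma^*(\psi)$.

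Two data of type $(0)$ never differ by an element of the open cone $\mathcal C$. Hence $\sigma^*$ is Lipschitz. We replace $\cU$ by the cylinder just constructed, and let $\cM$ be the graph of $\sigma^*$.

\emph{Step 4: conclusion.} Take $\tau=\la_0$. Solutions of type $(-)$ exist up to time $\la_0$. For the other two types, the blow up time satisfies $T^+-t\lesssim\la(t)$ on the collapse interval. By continuous dependence up to a time much closer to $0$ than $t_0$, we have $T^+<\la_0$ if $\cU$ is small.

For type $(+)$, Lemma \ref{boot} gives $\|\nabla u(t)\|\le C(u_0)(T^+-t)^{-4/7}$. If $M(u_0)<M(Q)+\alpha$, the dichotomy (F3) leaves only the log-log law. \qed

\subsection{Proof of Corollary \ref{cor}}
These solutions are pseudo-conformal by Lemma \ref{ref}, so the second assertion follows from Theorem \ref{main}. For the first, consider the set of corresponding pairs $(u_0,T)$ in the separable space $H^2\times\R$. Each pair has a neighborhood $\cU\times(0,T+\tau)$ in which all such pairs have their first component on one hypersurface $\cM$. Countably many of these neighborhoods cover the set. \qed

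\subsection{Proof of Theorem \ref{thmS}}
Suppose that $u_n(-1)\to S(-1)$ in $H^2$, and that each $u_n$ is of type $(-)$ and does not scatter. By continuous dependence and \eqref{C}, the turning times $t_{1,n}$ and the scales $\la_n(t_{1,n})$ tend to $0$. So $\la_n(t)\sim t$ for fixed $t\in(0,\la_0]$ and large $n$, and $\eta_n$ is bounded in $H^1$.

By compactness, a subsequence of $u_n(t)$ converges weakly in $H^1$, for every $t\in(0,\la_0]$, to a solution $u_\infty(t)$. This solution satisfies $\|\nabla u_\infty(t)\|\gtrsim1/t$ and $M(u_\infty)\le M(Q)$. By (F1) it is the expanding branch of $S$, up to symmetries. So it has mass $M(Q)$ and scatters.

The masses converge, hence $u_n(\la_0)\to u_\infty(\la_0)$ strongly in $L^2$. Therefore $u_n$ scatters for large $n$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thmQ}}
The map $u_0\mapsto e^{i-i|x|^2/4}u_0$ is an automorphism of $\mathcal Z$ which sends $Q$ to $S(-1)$. Let $\tilde u$ be the solution with this value at time $-1$, and let $\tilde T\le\infty$ be its maximal time. By \eqref{pc},
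\[
u(t,x)=\frac{e^{-i}}{1+t}\,e^{\frac{i|x|^2}{4(1+t)}}\,\tilde u\Big(-\frac1{1+t},\frac x{1+t}\Big).
\]
Theorems \ref{main} and \ref{thmS} apply to $\tilde u$. Since $\xi$ is Schwartz, $\cM$ pulls back to a Lipschitz hypersurface of $\mathcal Z$.

If $\tilde T>0$, then $u$ scatters, because the $L^4_{t,x}$ norm is invariant. This covers the side $\cU_-$.

If $\tilde T<0$, then $u$ blows up in finite time, and $\|\nabla u(t)\|=(1+t)^{-1}\|\nabla\tilde u\|+O(1)$. We get (3) on $\cM$ and (2) in $\cU_+$.

If $\tilde T=0$, then $\tilde u=\cT Q+u^*+o_{L^2}(1)$, by Lemma \ref{ref} or (F3). Let $\tilde\la$ be the scale of this bubble. The term $u^*$ is transformed into a free wave, up to $o_{L^2}(1)$. The bubble acquires the scale $\la(t)=(1+t)\tilde\la(-1/(1+t))$. On $\cM$ this tends to $p_*$. In $\cU_+$ it satisfies $\la^2=(2\pi+o(1))t/\log\log t$. In both cases $\la^2/t\to0$, so on the bubble the quadratic phase may be replaced by an affine one. We get (4) and (5).

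For small $a>0$, the data $(1-a)Q$, $(1+a)Q$, $e^{-ia|x|^2}Q$ and $Q$ are of types (1), (2), (3) and (4). The blow up time $T_a$ of $(1+a)Q$ tends to infinity as $a\to0$. Applying \eqref{pc} with $c=1/T_a$ to this solution gives type (5).

Types (1) and (2) are open. Off the hypersurface the only other type is (5). If $u$ is global, \eqref{pc} shows that $e^{ic|x|^2/4}u_0$ scatters for every $c>0$. These data tend to $u_0$ in $\mathcal Z$ as $c\to0$, which proves density. \qed

\appendix
\section{Proof of Lemma \ref{lemI}}
Give $X\cap H^1$ the inner product $(L\cdot,\cdot)$. The operator $\cA$ is skew-symmetric on it. By the Fredholm alternative for $L$, it is a bijection from $X\cap H^3$ to $X\cap H^1$. So it is skew-adjoint and invertible. Define
\[
\cI=\cA|\cA|^{-1}\Pi=\frac1\pi\,\mathrm{p.v.}\!\int_\R\mathcal R(\mu)\,d\mu,\qquad\mathcal R(\mu)=(\mu-\cA)^{-1}\Pi .
\]
It commutes with $\cA$, and $\cI^2=-\Pi$.

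Let $\mathcal R_0=(\mu+i(1-\Delta))^{-1}$, for which the same integral equals $-i$. We have
\[
\mathcal R=\mathcal R_0\Pi+\mathcal R_0\,iV\mathcal R=\Pi\mathcal R_0+\mathcal R\,iV\mathcal R_0 .
\]
The operator $\mathcal R$ is bounded on $H^1$, uniformly in $\mu$. By these identities the same is true on every $H^m$. Combining them gives
\[
\cI=-i\Pi+\frac1\pi\int_\R\mathcal R_0\big(iV\Pi+iV\mathcal R\,iV\big)\mathcal R_0\,d\mu .
\]
On polynomially weighted spaces, $\mathcal R_0:H^m\to H^{m+j}$ has norm $O(\langle\mu\rangle^{j/2-1})$ for $j=0,1$. So the integrand is local of order $-1$, with norms $O(\langle\mu\rangle^{-3/2})$. This proves that $K$ is local of order $-1$.

On $X$ we have $i\cI=L|\cA|^{-1}$. So $\cN$ is symmetric and nonnegative there, and $\cN(\cA g,g)=(L\cI g,g)=0$. The identity $\cN(g,h)=\cN(\Pi g,\Pi h)$ follows from $X\perp i\cK$.

If $g\in X\cap L^2$ and $\cN(g)=0$, then $i\cI g=0$, so $g=0$. Since $\cN(g)-\|g\|^2$ is a compact form, $\cN$ is coercive on $X\cap L^2$. \qed

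\section{Proof of Lemma \ref{lemE}}
Let $A=-i\Lambda$, which is self-adjoint. For Schwartz $g$ we have $H(g)=(Lg,\Lambda g)=(Ag,\cA g)$.

\emph{Proof of (1).} Let $g^\sharp=g+a\Lambda Q+a'iQ$, where $a,a'\in\R$ are chosen so that $(g^\sharp,\Lambda Q)=(g^\sharp,i\Lambda^2Q)=0$. Set $D(g)=(Ag^\sharp,g^\sharp)-(Ag,g)$, which has finite rank.

The difference $(\cA g)^\sharp-\cA g^\sharp$ lies in the span of $\Lambda Q$ and $iQ$. This span is orthogonal to $Ag^\sharp$. Hence $H^\sharp(g)=H(g^\sharp)$. If $g\in X$, then $g^\sharp$ satisfies the conditions of (F4), and $g=\Pi g^\sharp$. This proves (1).

\emph{Proof of (3).} First let $g\in X$ decay rapidly. By \eqref{Y}, $Lg=i\cI(1+Y)g$ and $L\cI g=-i(1+Y)g$. Also $(i\cI g,\Lambda g)=(ig,\Lambda\cI g)$. Therefore
\begin{equation}\label{HH}
H(g)+H(\cI g)=(i\cI Yg,\Lambda g)-(iYg,\Lambda\cI g).
\end{equation}
Moreover $\cE(g)=\cE(\cI g)=(Yg,i\cI g)$. So, with $K_1$ local of order $0$,
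\begin{equation}\label{BB}
B(g)+B(\cI g)=2(Yg,\ y\cdot\nabla g+K_1g).
\end{equation}

Now let $g\in X$ with $N_1=\|g\|_*$ and $N_2=\|Yg\|$ finite. Put $\chi_R=\chi(\cdot/R)$, and apply \eqref{BB} to $\Pi(\chi_Rg)$. Local operators are $O(R^{-N})$ on $|y|\ge\sqrt R$, for every $N$. So, modulo $O(R^CN_1N_2+R^{-1}N_1^2)$,
\[
B(g)+B(\cI g)\equiv-2\big([\Delta,\chi_R]g,\ y\cdot\nabla(\chi_Rg)\big)=2\big(\chi_R\Delta g,\ y\cdot\nabla(\chi_Rg)\big)\equiv2(\Delta g,\ \chi_R^2\,y\cdot\nabla g).
\]
The equality uses $(\Delta h,y\cdot\nabla h)=0$ for $h=\chi_Rg$. The last step uses $\Delta g=Wg-Yg$ on the support of $\nabla\chi_R$. Integrating by parts in polar coordinates $(r,\vartheta)$, we get
\begin{equation}\label{flux}
B(g)+B(\cI g)\equiv\int r\,|\partial_r\chi_R^2|\,\big(|\partial_rg|^2-r^{-2}|\partial_\vartheta g|^2\big)\,dy .
\end{equation}

It remains to bound the angular term. Let $h$ be the nonradial part of $g$, so that $\int|h|^2d\vartheta\le\int|\partial_\vartheta h|^2d\vartheta$ on every circle. Let $\phi=\min(r/R,R/r)$, $\psi=1-\chi_{\sqrt R}$ and $I=\int\psi\phi|\nabla h|^2$. Then
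\[
I=-(\Delta h,\psi\phi h)-\Re\int(\psi\phi'+\psi'\phi)\,\bar h\,\partial_rh .
\]
Since $|\phi'|=\phi/r$, the term with $\phi'$ is at most $I/2$. The term with $\psi'$ is $O(R^{-1/2}N_1^2)$. Since $\|\phi h\|\lesssim RN_1$, the first term is $O(RN_1N_2+R^{-1}N_1^2)$. For large $R$, the angular term in \eqref{flux} is $O(I)$. This proves (3), which is trivial for bounded $R$.

\emph{Proof of (2).} If $g\in X$ and $Yg$ is a real multiple of $g$, then $\cA g=c\,\cI g$ and $\cA\cI g=-cg$ for some $c\in\R$. The terms with $D$ cancel in $H^\sharp(g)+H^\sharp(\cI g)$. So (1) gives
\begin{equation}\label{pos}
H(g)+H(\cI g)\gtrsim\|g\|_*^2 .
\end{equation}

Suppose that $\cE$ takes a negative value on $X\cap H^1$. Let $-\mu=\inf\cE/\cN\in[-1,0)$. The nonnegative form $\cE+\mu\cN$ is a compact perturbation of $\|\nabla g\|^2+\mu\|g\|^2$. So the infimum is attained at some $g\ne0$, and $Yg=-\mu g$. By \eqref{Y}, $g$ is Schwartz. The right side of \eqref{HH} then vanishes, contradicting \eqref{pos}. By density, $\cE(g)\ge0$ for all $g\in X$ with $\|g\|_*<\infty$.

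The form $\cE$ is a compact perturbation of $\|\nabla g\|^2+\|g\|_\loc^2$. If it is not coercive, there is $g\ne0$ in $X$ with $\|g\|_*<\infty$ and $\cE(g,\cdot)=0$. Thus $Yg=0$. Letting $R\to\infty$ in \eqref{flux} gives $B(g)+B(\cI g)=0$. Also $\cE(g)=\cE(\cI g)=0$. So $H(g)+H(\cI g)=0$, which again contradicts \eqref{pos}. \qed

\section{Proof of Lemma \ref{kato}}
We use a bounded function of $A=-i\Lambda$ as a Morawetz multiplier. This idea appears in work of Soffer \cite{So}. The function below is chosen so that the commutator is close to the form $H$. For a large fixed $R$, let
\[
F(a)=\int_0^\infty Re^{-R\theta}\,\frac{\sin\theta a}{\sinh\theta}\,d\theta,\qquad F_0(a)=\frac{F(a)}a\Big(1+\frac{ia-1}R\Big).
\]
In the strip $|\Im a|\le2$ we have $F(a)=R\arctan(a/R)+O(\min(R^{-1},|a|R^{-2}))$. Hence, in this strip,
\begin{equation}\label{Fb}
|F|\lesssim R,\qquad|F_0|\lesssim1,\qquad|F_0-1|\lesssim\langle a\rangle/R .
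\end{equation}
An integration by parts also gives $|F'|\lesssim_R\langle a\rangle^{-1}$ there. For real $a$, $\Im F(a-i)=-(1+a^2/R^2)^{-1}$.

For $\Phi$ bounded and analytic in the strip,
\begin{equation}\label{mel}
\nabla\Phi(A)=\Phi(A-i)\nabla,\qquad|y|^2\Phi(A)=\Phi(A+2i)|y|^2 .
\end{equation}
In particular $\Phi(A)$ is bounded on $\jy^{\pm2}L^2$, with norm $O(\sup|\Phi|)$.

\emph{The commutator.} Let $g\in X$ be Schwartz, and define $h\in L^2$ by $g=h+R^{-1}y\cdot\nabla h$. Then
\[
\nabla h=(1+iA/R)^{-1}\nabla g,\qquad\|g-h\|_\loc\lesssim R^{-1}\|h\|_*,\qquad F(A)g=F_0(A)Ah .
\]
By \eqref{mel},
\[
(F(A)g,i\Delta g)=-(\Im F(A-i)\nabla g,\nabla g)=\|\nabla h\|^2 .
\]
In $(F_0(A)Ah,iVg)$, move $F_0(A)$ to the second factor. We have $\|Ah\|_\loc\lesssim\|h\|_*$ and $\|\jy^2(A+3i)Vh\|\lesssim\|h\|_*$. So \eqref{Fb} gives
\[
(F(A)g,iVg)=(Ah,iVh)+O(R^{-1})\|h\|_*^2=-(\Lambda h,Vh)+O(R^{-1})\|h\|_*^2 .
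\]
Let $\mathcal F(g)=(F(A)g,g)+D(g)$. Adding these identities, we find
\[
\mathcal F(g,\cA g)=H^\sharp(h)+O(R^{-1})\|h\|_*^2 .
\]
Also $(1-\Pi)h=O(R^{-1})\|h\|_*$. By Lemma \ref{lemE}(1), we can fix $R$ so that
\begin{equation}\label{mor}
\mathcal F(g,\cA g)\gtrsim\|h\|_*^2\gtrsim\|g\|_\loc^2 .
\end{equation}

The form $(F(A)g,g)$ is invariant under phase rotations and dilations. For translations, \eqref{mel} and the bound on $F'$ give
\begin{equation}\label{tr}
2|(F(A)g,\partial_jg)|=|((F(A)-F(A-i))\partial_jg,g)|\lesssim\|\nabla h\|\,\|g\| .
\end{equation}

\emph{The estimate.} After a time-dependent dilation, translation and phase rotation, $\cD$ becomes a Schr\"odinger operator with a Schwartz potential. So by approximation we may assume that the solution $g$ is Schwartz.

Let $\tilde g=\Pi g$ and $a=\sup_s\sum_j|a_j|$. Then $\cD\tilde g=\Pi(F_1+F_2)+[\cD,\Pi]g$, and the last term is $O(a\|g\|_\loc)$ in every Schwartz norm. Set
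\[
\mathrm{Err}=\int\big(a\|g\|_\loc^2+\|\jy^2F_1\|\,\|g\|_\loc+\|F_2\|\,\|g\|\big)\,ds .
\]
The operators $i$, $\Lambda$, $\nabla$ are skew-symmetric, and $K$ is local of order $-1$. So differentiating $\cN(\tilde g)$ gives
\[
\sup_s\|\tilde g\|^2\lesssim\|g(s_0)\|^2+\mathrm{Err}.
\]
Differentiating $\mathcal F(\tilde g)$, and using \eqref{mor} and \eqref{tr}, gives
\[
\int\|\tilde g\|_\loc^2\,ds\lesssim\Big(1+\int|a_2|^2ds\Big)\sup_s\|\tilde g\|^2+\mathrm{Err}.
\]
Since $a$ is small, the lemma follows from the Cauchy--Schwarz inequality. \qed

\end{document}
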